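# The Hausdorff dimension of self-affine tile boundaries and of invariant sets of expanding toral endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** The neighbor graph presents the boundary of a self-affine lattice tile as a graph-directed set. We use it to determine the Hausdorff dimension of the boundary for every expanding integer matrix and every standard digit set. The answer is in closed form when the characteristic polynomial is irreducible. The main step is a dimension formula for all ergodic measures of expanding toral endomorphisms. We also settle whether every compact invariant set of such an endomorphism carries an invariant measure of full dimension. This is true in dimension two and for totally irreducible matrices, but it can fail in every dimension $d\ge3$.

## 1. Introduction

Let $M$ be a $d\times d$ integer matrix whose eigenvalues all have modulus greater than $1$. Put $m=|\det M|$, and let $D$ be a complete residue system for $\mathbb Z^d/M\mathbb Z^d$. For $\xi\in D^{\mathbb N}$ and $u\in D^n$ write
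$$\pi(\xi)=\sum_{j\ge1}M^{-j}\xi_j,\qquad S(u)=\sum_{j=1}^nM^{n-j}u_j .$$
The map $S$ is injective on $D^n$. The *tile* $T=\pi(D^{\mathbb N})$ is the closure of its interior, and $T+\mathbb Z^d=\mathbb R^d$ [1, 19].

Following Bandt [2], we define the *neighbor graph*. Its vertices are the vectors $k=S(v)-S(u)$, with $u\ne v$ of equal length, for which $B_k=T\cap(T+k)$ is nonempty. There is an edge $k\to k'$ labelled $a\in D$ if $k'=Mk+b-a$ for some $b\in D$. Let $\rho$ be the spectral radius of its adjacency matrix. Bandt uses this graph and its strong components to study the topology of $\partial T$. We use them to find its Euclidean Hausdorff dimension.

### Previous results

*Tile boundaries.* The dimension of $\partial T$ is known when all eigenvalues have the same modulus, by work of Veerman, Strichartz–Wang and Duvall–Keesling–Vince [26, 25, 4]. For general $M$, Veerman gave upper and lower bounds. He and Lau [10] introduced a dimension based on a pseudo-norm, which is the one used in [2]. It also gives only bounds for the Euclidean dimension.

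*Invariant sets.* Kenyon and Peres [14, 15] treated direct sums of conformal toral endomorphisms. They proved that every compact invariant set of such a map carries an ergodic measure of full dimension. For the general problem see [9]. Das and Simmons [3] gave a counterexample among self-affine sponges with unequal linear parts, which leaves toral endomorphisms open; see [16, Problem 3]. For attractors with integer digits, Kirat's preprint [16] gives the dimension as a limit of dimensions of perturbed sets, together with a measure of full dimension. We do not use it.

*Overlaps.* Hochman [11, 12] treated self-similar measures with exponential separation, and Jordan and Rapaport [13] treated ergodic measures on the line. Rapaport [23, 24] treated diagonal systems with distinct exponents and Bernoulli measures, most recently assuming only that no coordinate has exact overlaps. That work extends the solution of the exact overlaps conjecture by OpenAI [22] and, independently, Kittle and Kogler (see [24]).

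Some cases of Theorem A can be extracted from these works by approximation, for instance irreducible matrices with $d\le3$ or with real eigenvalues of distinct moduli. They do not cover general combinations of rotations, repeated moduli, Jordan blocks and exact overlaps. Results that assume irreducible linear parts, such as [18], do not apply to a single matrix with eigenvalues of different moduli.

### New results

**Theorem A.** Let $R$ be the spectral radius of $M$. Suppose that every irreducible factor over $\mathbb Q$ of the characteristic polynomial has a root of modulus $R$. Then
$$\dim_H\partial T=\dim_B\partial T=d-\frac{\log(m/\rho)}{\log R}.$$

The hypothesis holds whenever the characteristic polynomial is irreducible, and in particular whenever $m$ is prime.

For general matrices we need some notation. Let $\chi_1<\dots<\chi_s$ be the distinct logarithms of the moduli of the eigenvalues. Let $\mathbb R^d=E_1\oplus\dots\oplus E_s$ be the corresponding invariant splitting. Put
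$$w_i=1/\chi_i-1/\chi_{i+1},\qquad\text{where }1/\chi_{s+1}=0.$$
Let $\mathcal L$ be the set of rational $M$-invariant subspaces. Write $S_n=S(\xi_1\dots\xi_n)$. For $U\in\mathcal L$ and a probability measure $P$ on $D^{\mathbb N}$ invariant under the shift $\sigma$, define
$$h_P(U)=\lim_n\frac1nH_P(S_n\bmod U),\qquad c_i(U)=\sum_{j\le i}\chi_j\dim(U\cap E_j),$$
$$\Phi(P)=\sum_{i=1}^s w_i\inf_{U\in\mathcal L}\big(h_P(U)+c_i(U)\big).$$

Call $M$ *nondegenerate* if no ratio of two distinct eigenvalues is a root of unity. This can always be arranged by replacing $(M,D)$ with $(M^p,S(D^p))$, which does not change $T$.

**Theorem B.** If $M$ is nondegenerate and $P$ is ergodic, then $\dim\pi P=\Phi(P)$.

A *subshift* is a nonempty closed set $\Sigma\subset D^{\mathbb N}$ with $\sigma\Sigma\subset\Sigma$. It has the *gluing property* if there is $N$ such that any two of its words $u,v$ occur in one of its words $ucv$ with $|c|\le N$. Write $\Phi(\Sigma)$ for the maximum of $\Phi$ over invariant measures on $\Sigma$.

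**Theorem C.** Let $M$ be nondegenerate.

1. If $\Sigma$ has the gluing property, then $\dim_H\pi(\Sigma)=\Phi(\Sigma)$. The maximizing measure is unique and ergodic.
2. For a strong component $\mathcal C$ of the neighbor graph that contains a cycle, let $\Sigma_{\mathcal C}$ be the set of label sequences of infinite paths in $\mathcal C$. Then $\dim_HB_k$ is the maximum of $\Phi(\Sigma_{\mathcal C})$ over the components reachable from $k$, and
$$\dim_H\partial T=\max_{\mathcal C}\Phi(\Sigma_{\mathcal C}).$$

Now let $M$ act on $\mathbb T^d$. The Kaplan–Yorke dimension associated with entropy $h$ is $\varphi(h)=\sum_iw_i\min\{h,c_i(\mathbb R^d)\}$.

**Theorem D.**

1. Suppose all powers of $M$ have irreducible characteristic polynomial. Then every ergodic measure $\mu$ on $\mathbb T^d$ has dimension $\varphi(h(\mu))$. Every nonempty compact invariant set $K$ satisfies $\dim_HK=\dim_BK=\varphi(h_{\rm top}(K))$.
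2. For these matrices, and for all $M$ when $d\le2$, every nonempty compact invariant set carries an ergodic measure of full Hausdorff dimension.
3. For every $d\ge3$ there are $M$ and a compact set $K=MK\subset\mathbb T^d$ with $\dim_HK\ge3/2$, such that all invariant measures on $K$ are carried by one set of dimension less than $1.3$.

**Sources of the method.** The alternative between a saturated subspace and the absence of entropy at fine scales is Hochman's [12]. We obtain it for all ergodic measures without an inverse theorem. Instead we use the additional-invariance argument for leafwise measures, familiar from measure rigidity [20]. The averaging over scales in §3 is a variant of that in [21, 14]. Lemma 6 is an analogue of Feng's uniqueness theorem for weighted equilibrium states [6].

## 2. Rational quotients

By subadditivity, $h_P(U)=\inf_nH_P(S_n\bmod U)/n$. As usual, it follows that $P\mapsto h_P(U)$ is upper semicontinuous and affine. Since $S$ is injective, $h_P(0)$ is the entropy of $P$.

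For $U\subset U'$ in $\mathcal L$ we have
$$h_P(U')\le h_P(U)\le h_P(U')+c_s(U')-c_s(U).\tag{1}$$
Indeed, values of $S_n\bmod U$ that agree modulo $U'$ differ by lattice points of $U'/U$ lying in the $M^n$-image of a fixed ball. There are $O(|\det M_{U'/U}|^n)$ such points.

The classes of $S_n$ modulo $U$ and $U'$ together determine its class modulo $U\cap U'$. Each of them determines its class modulo $U+U'$. Hence
$$h_P(U+U')+h_P(U\cap U')\le h_P(U)+h_P(U').\tag{2}$$
Every invariant subspace is the sum of its intersections with the $E_j$. Therefore $c_i$ satisfies (2) with equality.

A *flag* is a sequence $\mathbf U=(U_1\supset\dots\supset U_s=0)$ in $\mathcal L$, with repetitions allowed. Put
$$\Psi(P,\mathbf U)=\sum_iw_i\big(h_P(U_i)+c_i(U_i)\big).$$

**Lemma 1.** $\Phi(P)=\inf_{\mathbf U}\Psi(P,\mathbf U)$. In particular, $\Phi$ is upper semicontinuous.

*Proof.* Let $f_i=h_P+c_i$. For $i<k$ the function $c_k-c_i$ is monotone under inclusion, so (2) gives
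$$f_i(U+U')+f_k(U\cap U')\le f_i(U)+f_k(U').$$
Choose $U_i$ minimizing $f_i$ up to $\varepsilon$. For the pairs $i<k$ in lexicographic order, replace $(U_i,U_k)$ by $(U_i+U_k,U_i\cap U_k)$. The result is a decreasing sequence whose terms minimize the $f_i$ up to $s\varepsilon$. By (1), the subspace $0$ minimizes $f_s$, so we may take $U_s=0$. ∎

## 3. Upper bounds

Write $S_{a,b}=S(\xi_{a+1}\dots\xi_b)$. For large $t$, put $n_i=\lfloor t/\chi_i\rfloor$ and $n_{s+1}=0$.

**Lemma 2.** Fix a flag, and prescribe $S_{n_{i+1},n_i}\bmod U_i$ for $1\le i\le s$. The corresponding points $\pi(\xi)$ can be covered by
$$\exp\Big(t\sum_iw_ic_i(U_i)+o(t)\Big)$$
cubes of side $e^{-t}$, uniformly in the prescribed classes.

*Proof.* Put $U_0=\mathbb R^d$. Two such points differ by $\sum_{i=0}^{s-1}M^{-n_{i+1}}y_i$, where the $y_i\in U_i$ are bounded.

In $E_j$ choose an orthonormal basis adapted to the subspaces $U_i\cap E_j$. Consider a basis vector in $U_i\cap E_j$ that is orthogonal to $U_{i+1}\cap E_j$. Only $y_0,\dots,y_i$ contribute to this coordinate of the difference, so the coordinate has size at most $\exp(-t\chi_j/\chi_{i+1}+o(t))$. Its range is covered by
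$$\exp\Big(t\chi_j\sum_{j\le k\le i}w_k+o(t)\Big)$$
intervals of length $e^{-t}$. Multiplying over all basis vectors gives the claim. ∎

Thus, for any probability measure $\theta$ on $D^{\mathbb N}$,
$$H_\theta(\lfloor e^t\pi\rfloor)\le\sum_iH_\theta(S_{n_{i+1},n_i}\bmod U_i)+t\sum_iw_ic_i(U_i)+o(t).\tag{3}$$
If $P$ is ergodic, then $\pi P$ is exact dimensional [7], so its dimension equals its entropy dimension. Hence (3) and Lemma 1 give
$$\dim\pi P\le\Phi(P).\tag{4}$$

**Proposition 3.** Every subshift satisfies $\dim_H\pi(\Sigma)\le\Phi(\Sigma)$.

*Proof.* Let $0<\alpha<\dim_H\pi(\Sigma)$. Lift a Frostman measure to a measure $\theta$ on $\Sigma$. Then the left side of (3) is at least $\alpha t-O(1)$. Let $P$ be a limit point, as $N\to\infty$, of
$$\theta_N=\frac1{\log N}\int_1^N\sigma^{\lfloor x\rfloor}\theta\,\frac{dx}x.$$
It is an invariant measure on $\Sigma$.

Fix $\ell$. The function $F_U(\theta)=H_\theta(S_\ell\bmod U)/\ell$ is continuous and concave. Cutting into blocks of length $\ell$ and averaging over the $\ell$ offsets gives
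$$H_\theta(S_{a,b}\bmod U)\le\sum_{a\le k<b}F_U(\sigma^k\theta)+2\ell\log m.\tag{5}$$

Fix a flag and put $f_i(x)=F_{U_i}(\sigma^{\lfloor x\rfloor}\theta)$. By (3) and (5),
$$\alpha t\le\sum_i\int_{t/\chi_{i+1}}^{t/\chi_i}f_i(x)\,dx+t\sum_iw_ic_i(U_i)+o(t).$$
Integrate against $dt/t^2$ over $[1,N]$. By Fubini's theorem, the $i$th integral contributes $w_i\int_1^Nf_i(x)\,dx/x+O(1)$. Divide by $\log N$, use concavity, and pass to the limit. This yields
$$\alpha\le\sum_iw_i\big(F_{U_i}(P)+c_i(U_i)\big).$$
The measure $P$ depends on neither $\ell$ nor the flag. Let $\ell\to\infty$ and apply Lemma 1. ∎

## 4. Proof of Theorem B

Extend the ergodic measure $P$ to $\Omega=D^{\mathbb Z}$. Let $\mathcal P_a$ be the $\sigma$-algebra generated by the coordinates $\xi_j$ with $j\le a$, and put $\mathcal P=\mathcal P_0$. We write $I$ for mutual information and $\xi_a^b$ for $(\xi_a,\dots,\xi_b)$.

Fix $i$. Let $x\mapsto\bar x$ be the projection onto $E=E_1\oplus\dots\oplus E_i$ along the other summands. Put
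$$X_a=\sum_{j>a}M^{-j}\bar\xi_j,\qquad X=X_0,\qquad \kappa_i=I(\xi_1;X\mid\mathcal P).$$
Feng's Ledrappier–Young formula [7, Theorems 1.2 and 1.3], applied to the maps $x\mapsto M^{-1}(x+a)$, states that $\pi P$ is exact dimensional and that, with $\kappa_0=0$,
$$\dim\pi P=\sum_i\frac{\kappa_i-\kappa_{i-1}}{\chi_i}=\sum_iw_i\kappa_i.$$
In view of (4), Theorem B follows from the next proposition.

**Proposition 4.** If $M$ is nondegenerate, then $\kappa_i\ge\inf_{U\in\mathcal L}(h_P(U)+c_i(U))$.

Write $\kappa=\kappa_i$. The multiplicative Jordan decomposition gives $M|_E=M_eM_+$ with commuting factors. Here $M_+$ has positive eigenvalues, and the powers of $M_e$ are dense in a compact abelian Lie group $\mathcal K$. Give $E$ a $\mathcal K$-invariant inner product.

We write $[x]$ for the cell containing $x$ in a fixed unit grid of $E$. We write $\nu+v$ for the translate of a measure, and $\propto$ for equality up to a positive factor.

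### Step 1. A limit measure

Choose a Borel version $\mu^\omega$ of the law of $X$ given $\mathcal P$, depending only on $(\omega_j)_{j\le0}$. Define
$$\nu_0^\omega=\mu^\omega-X(\omega),\qquad \nu_n^\omega=M^n\nu_0^{\sigma^{-n}\omega}.$$
Thus $\nu_n^\omega$ is the law of $X_{-n}$ given $\mathcal P_{-n}$, recentered at $X_{-n}(\omega)$.

Let $G$ be a standard Gaussian vector in $E$, independent of $\omega$, with density $g$. Let $\mathcal F_n$ be generated by $\mathcal P_{-n}$ and $X_{-n}-G$. Since $X_{-n-1}=M^n\bar\xi_{-n}+X_{-n}$, these $\sigma$-algebras decrease. Call their intersection $\mathcal F$.

By Bayes' rule, the law of $G$ given $\mathcal F_n$ is proportional to $g\cdot(\nu_n^\omega+G)$. By reverse martingale convergence, these laws converge weakly, almost surely, to the law of $G$ given $\mathcal F$. Almost surely the support of that law contains $G$.

Now divide by the positive continuous function $g$ and translate back. Fix $\psi\in C_c(E)$ with $\psi\ge0$ and $\psi(0)>0$. We find that, for almost every $\omega$, the measures $\nu_n^\omega/\nu_n^\omega(\psi)$ converge vaguely to a Radon measure $\nu^\omega$ whose support contains $0$. Moreover,
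$$\operatorname{Law}(G\mid\mathcal F)\propto g\cdot(\nu^\omega+G).\tag{6}$$

The set where this convergence holds is invariant, and on it $\nu^{\sigma\omega}\propto M\nu^\omega$. If two of its points $\omega,\omega'$ agree at all sufficiently negative coordinates, then the definition of $\nu_n$ gives
$$\nu^{\omega'}\propto\nu^\omega-\delta(\omega,\omega'),\qquad \delta(\omega,\omega')=\sum_{j\in\mathbb Z}M^{-j}(\bar\omega'_j-\bar\omega_j).\tag{7}$$

### Step 2. Its stabilizer

Let $V(\omega)=\{v\in E:\nu^\omega+v\propto\nu^\omega\}$. This is a closed subgroup, it depends measurably on $\omega$, and $V(\sigma\omega)=MV(\omega)$.

Let $r(\omega)\in(0,\infty]$ be the distance from $0$ to the points of $V(\omega)$ outside its identity component. Since $M$ is expanding, $r(\sigma^n\omega)\to\infty$. Poincaré recurrence forces $r=\infty$ almost surely. So $V$ is a linear subspace.

On $V(\omega)$ the proportionality factor has the form $e^{\ell_\omega(v)}$ with $\ell_\omega$ linear, and $\ell_{\sigma\omega}=\ell_\omega\circ M^{-1}$. Thus $\|\ell_{\sigma^n\omega}\|\to0$, and recurrence gives $\ell_\omega=0$. Hence **$\nu^\omega$ is invariant under translations by $V(\omega)$.**

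For any subspace $V'$, the sequence $M_+^nV'$ converges to an $M_+$-invariant subspace. This follows from the Jordan form of $M_+$ on an exterior power. Hence every limit point of $M^nV'$ is $M_+$-invariant. By recurrence, $M_+V=V$ almost surely, and so $V(\sigma\omega)=M_eV(\omega)$.

By ergodicity, $V$ is distributed as $kV_0$, where $V_0$ is a fixed $M_+$-invariant subspace and $k$ has Haar distribution on $\mathcal K$. This factor is a rotation, so it has zero entropy. Consequently $V$ is measurable with respect to every $\mathcal P_a$, and hence with respect to $\mathcal F$, modulo null sets. We restrict to an invariant conull set on which all these properties hold and $V$ is a function of the past.

Put $J=\log\det(M_+|_{V_0})$. The Jacobian of $M^n$ on $V$ is $e^{nJ}$. Let $\Pi_n$ be the orthogonal projection onto $(M^nV)^\perp$.

### Step 3. Entropy transverse to the stabilizer

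We claim that
$$H([\Pi_nM^nX]\mid\mathcal P)\le n(\kappa-J)+O(1).\tag{8}$$
We prove this by estimating $H([M^nG]\mid\mathcal F)$ from both sides. All $O(1)$ terms in this step are uniform in the indices.

Put $a_n=H([M^nX]\mid\mathcal P)$. The word $\xi_1^n$ determines $[M^nX]$ up to boundedly many choices. By the chain rule and stationarity,
$$a_n\le I(\xi_1^n;X\mid\mathcal P)+O(1)=n\kappa+O(1).$$
Since $X_{-j}-G$ is $\mathcal F_j$-measurable and $H([G])<\infty$, we have $H([X_{-j}]\mid\mathcal F_j)=O(1)$. Therefore
$$H([M^nG]\mid\mathcal F_j)\le H([M^nX_{-j}]\mid\mathcal P_{-j},[X_{-j}])+O(1)=a_{n+j}-a_j+O(1).$$
The left side increases to $H([M^nG]\mid\mathcal F)$ as $j\to\infty$. Averaging over $j=0,n,2n,\dots$ gives
$$H([M^nG]\mid\mathcal F)\le n\kappa+O(1).$$

In the other direction, $\Pi_nM^nG$ is determined by $V$ and $\Pi_0G$. So
$$H([M^nG]\mid\mathcal F)\ge H([\Pi_nM^nG]\mid\mathcal F_0)+H([M^nG]\mid\mathcal F,\Pi_0G)-O(1).$$
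By (6) and the $V$-invariance of $\nu^\omega$, the $V$-component of $G$ is standard Gaussian given $\mathcal F$ and $\Pi_0G$. Each value of $[M^nG]$ thus has conditional probability $O(e^{-nJ})$. So the second term is at least $nJ-O(1)$.

Up to $O(1)$, the first term equals
$$H([\Pi_nM^nX]\mid\mathcal P,X-G)\ge H([\Pi_nM^nX]\mid\mathcal P)-I(X;X-G\mid\mathcal P).$$
The last mutual information is finite because $X$ is bounded and $G$ is Gaussian. This proves (8).

### Step 4. No further entropy at finer scales

Put $Y=M^{-n}\bar S_n$. We claim that, for every fixed integer $q\ge2$,
$$H([\Pi_{qn}M^{qn}Y]\mid\mathcal P)\le n(\kappa-J)+o(n).\tag{9}$$

Fix $0<\varepsilon<1/2$ and put $B=\|M|_E\|$. By Lusin's theorem, $\nu$ and $V$ are continuous on a compact set $\Omega_\varepsilon$ of measure greater than $1-\varepsilon$.

There is $L$ with the following property. If $\omega,\omega'\in\Omega_\varepsilon$ agree on $[-L,L]$ and at all sufficiently negative coordinates, then
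$$|\Pi_0(\omega)\,\delta(\omega,\omega')|\notin[\tfrac12,B+\tfrac12].\tag{10}$$
Suppose not, and take counterexamples with $L\to\infty$. Along a subsequence both points converge to the same $\omega\in\Omega_\varepsilon$, and the projected displacements converge to a nonzero vector $v\perp V(\omega)$. By $V$-invariance, we may replace $\delta$ in (7) by its projection. In the limit we get $\nu^\omega\propto\nu^\omega-v$. Thus $v\in V(\omega)$, a contradiction.

Increase $L$ so that all sums $\sum_{j>L}M^{-j}(\bar a_j-\bar a_j')$ with $a_j,a_j'\in D$ have norm at most $1/2$. Define the set of bad times
$$\mathcal B=\{j\in(n+L,qn]:\sigma^j\omega\notin\Omega_\varepsilon\}.$$
Then $\mathbb E|\mathcal B|\le\varepsilon qn$ and $H(\mathcal B)\le qnH(\varepsilon,1-\varepsilon)$.

Fix the past, the word $\xi_{n+1}^{qn+L}$, the set $\mathcal B$, and the cell $[\Pi_nM^nX]$. Let $\mathcal Y$ be the finite set of values of $Y$ compatible with these data. The past determines the seminorms $|y|_j=|\Pi_jM^jy|$, and they satisfy $|y|_j\le B|y|_{j-1}$.

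Let $j\in(n+L,qn]\setminus\mathcal B$, and let $\omega,\omega'$ be compatible with the data. Then (10) applies to $\sigma^j\omega$ and $\sigma^j\omega'$. Their displacement is within $1/2$ of $M^j(Y(\omega')-Y(\omega))$. Hence
$$|y-y'|_j\notin[1,B]\qquad\text{for all }y,y'\in\mathcal Y.\tag{11}$$

Let $N_j$ be the least number of parts in a partition of $\mathcal Y$ into sets of $|\cdot|_j$-diameter less than $1$. Since $M^n(X-Y)$ is bounded, $N_n=O(1)$. We always have $N_j\le CN_{j-1}$, with $C$ depending only on $B$ and $d$. When (11) holds, a set of $|\cdot|_{j-1}$-diameter less than $1$ also has $|\cdot|_j$-diameter less than $1$. In that case $N_j\le N_{j-1}$.

It follows that $\log N_{qn}=O(|\mathcal B|+L+1)$, and therefore
$$H([\Pi_{qn}M^{qn}Y]\mid\mathcal P,\xi_{n+1}^{qn+L})\le H([\Pi_nM^nX]\mid\mathcal P)+qnH(\varepsilon,1-\varepsilon)+O(\varepsilon qn+L+1).$$
Put $n'=(q-1)n+L$. Removing the conditioning on $\xi_{n+1}^{qn+L}$ costs at most
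$$I(\xi_1^n;\xi_{n+1}^{qn+L}\mid\mathcal P)\le H(\xi_1^{n'})-n'h_P(0)=o(n).$$
Apply (8), divide by $n$, let $n\to\infty$, and then let $\varepsilon\to0$. This proves (9).

### Step 5. Passing to a rational subspace

Let $\mathcal K^\circ$ be the identity component of $\mathcal K$, and put $V_*=\bigcap_{k\in\mathcal K^\circ}kV_0$. This subspace is invariant under $M_+$ and $\mathcal K^\circ$, hence under some power $M^p$.

By nondegeneracy, $x\mapsto x^p$ is injective on the spectrum of $M$, and its derivative does not vanish there. So $M$ is a polynomial in $M^p$. Hence $V_*$ is invariant under $M$, and therefore under $\mathcal K$. In particular, $V_*$ is the intersection of the $kV_0$ over any one component of $\mathcal K$. Also $c_i(V_*)\le J$, since $V_*\subset V_0$.

There are $C,\alpha>0$ such that
$$P\big(\operatorname{dist}(z,V)<t\operatorname{dist}(z,V_*)\big)\le Ct^\alpha\qquad(z\in E,\ t>0).\tag{12}$$
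To prove this, it suffices to take unit vectors $z\perp V_*$. On each component of $\mathcal K$, the function $k\mapsto\operatorname{dist}(z,kV_0)^2$ is a trigonometric polynomial with frequencies in a fixed finite set. By compactness, its maximum is bounded below uniformly in $z$. The Turán–Nazarov inequality [8] states that such polynomials satisfy $\sup|f|\le C'|A|^{-b}\sup_A|f|$ for every set $A$ of positive Haar measure, with $C'$ and $b$ depending only on the frequency set. This gives (12).

Let $\Delta_n=S(D^n)-S(D^n)$. It consists of at most $m^{2n}$ integer vectors, each of norm at most $e^{C_1n}$. Fix $\beta>C_1d$ and define
$$U^{(n)}=\operatorname{span}\{M^jz:\ z\in\Delta_n,\ \operatorname{dist}(\bar z,V_*)\le e^{-\beta n},\ 0\le j<d\}.$$
By the Cayley–Hamilton theorem, $U^{(n)}\in\mathcal L$.

Choose a basis of $U^{(n)}$ among these generators. Its exterior product is a nonzero integer vector, so it has norm at least $1$. By Cramer's rule, a unit vector $u\in U^{(n)}$ has coefficients $O(e^{C_1dn})$ in this basis. Thus $\operatorname{dist}(\bar u,V_*)=o(1)$, uniformly in $u$.

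For $j\le i$, projecting onto $E_j$ shows that every unit vector of $U^{(n)}\cap E_j$ is within $o(1)$ of $V_*\cap E_j$. For large $n$ we therefore have $\dim(U^{(n)}\cap E_j)\le\dim(V_*\cap E_j)$, and so
$$c_i(U^{(n)})\le J.\tag{13}$$

Choose $\gamma>2\alpha^{-1}\log m$. By (12) and a union bound, there is a $\mathcal P$-measurable event of probability $1-o(1)$ on which
$$|\Pi_n\bar z|\ge e^{-\gamma n}\operatorname{dist}(\bar z,V_*)\qquad\text{for all }z\in\Delta_n.$$
Fix a past in this event. Suppose two words $u,v\in D^n$ give the same cell $[\Pi_{qn}M^{qn}Y]$, and put $z=S(u)-S(v)$. Then $M^{(q-1)n}\bar z$ lies within $O(1)$ of $M^{qn}V$. So
$$|\Pi_n\bar z|=O(\|M^{-(q-1)n}\|).$$
If $q$ is a large enough constant, this is at most $e^{-(\beta+\gamma)n}$. Then $z\in U^{(n)}$.

Thus, on this event, the past and the cell determine $S_n\bmod U^{(n)}$. Using (9) and $I(\xi_1^n;\mathcal P)=o(n)$, we obtain
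$$nh_P(U^{(n)})\le H(S_n\bmod U^{(n)})\le n(\kappa-J)+o(n).$$
Together with (13), this gives $h_P(U^{(n)})+c_i(U^{(n)})\le\kappa+o(1)$. Proposition 4 and Theorem B follow. ∎

## 5. Proof of Theorem C(1)

By Proposition 3 and Theorem B, it suffices to show that $\Phi$ has a unique maximizer on $\Sigma$ and that this maximizer is ergodic. There are two difficulties: $\Phi$ need not be affine, and $\mathcal L$ may be infinite.

For a finitely supported probability vector $p$ on flags, put
$$\Psi_p(P)=\sum_{\mathbf U}p(\mathbf U)\Psi(P,\mathbf U),\qquad f(p)=\max_P\Psi_p(P).$$
Here $P$ ranges over the invariant measures on $\Sigma$, a compact convex set. The function $\Psi_p(P)$ is affine in both variables and upper semicontinuous in $P$. The minimax theorem [5] therefore gives $\inf_pf(p)=\Phi(\Sigma)$.

**Lemma 5.** This infimum is attained.

*Proof.* We use the uncrossing method of submodular optimization. Flags form a lattice under termwise sum $\vee$ and intersection $\wedge$. The rank $r(\mathbf U)=\sum_i\dim U_i$ is modular and strictly increasing. Put $Q(p)=\sum p(\mathbf U)r(\mathbf U)^2$.

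Sample $\mathbf U,\mathbf U'$ independently from $p$. Let $\tilde p$ be the law of $\mathbf U\vee\mathbf U'$ or $\mathbf U\wedge\mathbf U'$, chosen by a fair coin. By (2), $f(\tilde p)\le f(p)$. Writing $r_\vee=r(\mathbf U\vee\mathbf U')$, modularity gives
$$Q(\tilde p)-Q(p)=\mathbb E\big[(r_\vee-r(\mathbf U))(r_\vee-r(\mathbf U'))\big]\ge\Pr\big(\mathbf U\ne\mathbf U',\ r(\mathbf U)=r(\mathbf U')\big).$$

Let $Q_*=\lim_{\varepsilon\downarrow0}\sup\{Q(p):f(p)\le\Phi(\Sigma)+\varepsilon\}$. Choose $p_n$ with $f(p_n)\to\Phi(\Sigma)$ and $Q(p_n)\to Q_*$. Apply the last inequality to $(p_n+p_{n'})/2$. Since $f$ is convex, the definition of $Q_*$ forces
$$(p_n\times p_{n'})\{\mathbf U\ne\mathbf U',\ r(\mathbf U)=r(\mathbf U')\}\to0\qquad(n,n'\to\infty).$$

Pass to a subsequence along which the mass of each rank converges. Consider a rank with positive limiting mass. The case $n=n'$ shows that this mass concentrates on a single flag. The case $n\ne n'$ shows that this flag is eventually constant. So $p_n$ converges in $\ell^1$ to a finitely supported $p_*$. Since $\Psi$ is bounded, $f(p_*)=\Phi(\Sigma)$. ∎

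As $\Phi\le\Psi_{p_*}$, every maximizer of $\Phi$ also maximizes $\Psi_{p_*}$. Up to a constant, $\Psi_{p_*}(P)$ is a finite sum $\sum_Ua_Uh_P(U)$ with $a_U\ge0$ and $a_0\ge w_s>0$. The next lemma therefore finishes the proof.

**Lemma 6.** If $\Sigma$ has the gluing property, such a sum has a unique maximizer, and it is ergodic.

*Proof.* Let $\Lambda$ be the maximum. For a random word $u$ of $\Sigma$ of length $n$, put
$$\mathcal H(u)=\sum_Ua_UH(S(u)\bmod U).$$
Let $Z_n$ be the largest possible value of $\mathcal H(u)$. Extend a maximizing law to a measure on $\Sigma$, and average its first $n$ shifts. By (5) and concavity, taking a weak limit and then letting $\ell\to\infty$ gives $\limsup Z_n/n\le\Lambda$.

For words $u,v$ of $\Sigma$, choose a word $u*v=ucvc'$ of $\Sigma$ with $|c|+|c'|=N$. The class of $S(u*v)$ modulo $U$ determines those of $S(u)$ and $S(v)$ up to boundedly many choices. Indeed, there are boundedly many pairs $c,c'$, the vector $M^{-|cvc'|}S(u*v)-S(u)$ is bounded, and $\mathbb Z^d$ has discrete image in $\mathbb R^d/U$. So, for independent $u$ and $v$,
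$$\mathcal H(u*v)\ge\mathcal H(u)+\mathcal H(v)-C.$$
Gluing many independent copies of a maximizing word now gives
$$Z_n\le(n+N)\Lambda+C.\tag{14}$$

The maximizers form a compact face of the set of invariant measures, so its extreme points are ergodic. Suppose there are two of them, $P'$ and $P''$. Fix $L$, and choose $k$ uniformly in $\{1,\dots,L\}$. Given $k$, choose independent words $u$ of length $kn$ according to $P'$ and $v$ of length $(L+1-k)n$ according to $P''$.

Conditionally on $k$, we have $\mathcal H(u*v)\ge(L+1)n\Lambda-C$. By the ergodic theorem, $u*v$ determines $k$ with probability tending to $1$ as $n\to\infty$. So removing the conditioning on $k$ adds $\log L-o(1)$ to the entropy with $U=0$. It does not decrease the other entropies. Hence
$$Z_{(L+1)n+N}\ge(L+1)n\Lambda-C+a_0\log L-o(1).$$
For large $L$ this contradicts (14). The face therefore has one extreme point, and so it is a single ergodic measure. ∎

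## 6. Tile boundaries

We first recall why the neighbor graph describes $\partial T$; compare [2, §4].

Comparing volumes in $M^nT=\bigcup_{u\in D^n}(T+S(u))$ shows that these translates have disjoint interiors. As $T$ is the closure of its interior, $B_k\subset\partial T$ for every vertex $k$. Conversely, choose $u$ with $T+S(u)\subset\operatorname{int}M^nT$. Every boundary point of this translate lies in another translate. So $\partial T=\bigcup_kB_k$.

Subdividing $T$ and $T+k$ once gives
$$B_k=\bigcup_{k\xrightarrow{a}k'}M^{-1}(B_{k'}+a).$$
Thus $B_k$ is the image under $\pi$ of the label sequences of infinite paths from $k$.

**Proof of Theorem C(2).** Every infinite path eventually stays in one strong component. So $B_k$ is covered by countably many affine copies of the sets $\pi(\Sigma_{\mathcal C})$ with $\mathcal C$ reachable from $k$. Conversely, each of these sets is a finite union of pieces that have affine copies inside $B_k$. Each $\Sigma_{\mathcal C}$ has the gluing property, so part (1) applies. ∎

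**Proof of Theorem A.** The boundary is covered by $\rho^ne^{o(n)}$ translates of $M^{-n}T$. Its neighborhood of radius $\|M^n\|^{-1}=R^{-n+o(n)}$ therefore has volume at most $(\rho/m)^ne^{o(n)}$. Hence
$$\overline{\dim}_B\,\partial T\le d-\frac{\log(m/\rho)}{\log R}.$$
The boundary of a bounded set with interior has dimension at least $d-1$. It follows that $\rho\ge m/R$.

In the relation $k'=Mk+b-a$, the pair $(k',a)$ determines $b$ and then $k$. So a path is determined by its labels and its last vertex. Therefore some $\Sigma_{\mathcal C}$ has topological entropy $\log\rho$.

Grouping digits into blocks of length $p$ replaces $M,m,R,\rho$ by their $p$th powers. This preserves both the hypothesis and the formula, so we may assume that $M$ is nondegenerate. Take an ergodic $P$ on $\Sigma_{\mathcal C}$ with entropy $\log\rho$.

Let $U\in\mathcal L$ be a proper subspace, and let $i<s$. By hypothesis, $M$ has an eigenvalue of modulus $R=e^{\chi_s}$ on $\mathbb R^d/U$. Using (1) and $\rho\ge m/R$, we get
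$$h_P(U)\ge\log\rho-c_s(U)\ge c_s(\mathbb R^d)-c_s(U)-\chi_s\ge c_i(\mathbb R^d)-c_i(U).$$
So for $i<s$ the $i$th infimum in $\Phi(P)$ equals $c_i(\mathbb R^d)$. For $i=s$ it equals $\log\rho$. Since $\sum_iw_ic_i(\mathbb R^d)=d$ and $c_s(\mathbb R^d)=\log m$, Theorem B gives
$$\dim_H\partial T\ge\Phi(P)=d-\frac{\log(m/\rho)}{\chi_s}.\qquad∎$$

**Example.** Bandt's three-dimensional twindragon with characteristic polynomial $x^3-x^2+x-2$ has $R\approx1.3532$. Its boundary equations [2, Example 6.5] show that $1/\rho$ is the least positive root of $(1-4z^4)(1-2z^2)=z^3$. Thus $\rho\approx1.7387$, and the boundary has dimension approximately $2.537$.

## 7. Proof of Theorem D

The map $\pi\bmod\mathbb Z^d$ is a factor map from the shift onto $(\mathbb T^d,M)$. It is boundedly many-to-one, because $S_n$ is a lattice point within bounded distance of $M^n\pi(\xi)$. Hence it preserves entropy. Invariant measures lift to invariant measures, and ergodic ones lift to ergodic ones. Reduction modulo $\mathbb Z^d$ preserves the dimensions considered here. In parts (1) and (2), let $\Sigma$ be the preimage of $K$.

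**Part (1).** Here $M$ is nondegenerate and $\mathcal L=\{0,\mathbb R^d\}$. So $\Phi(P)=\varphi(h_P(0))$, and Theorem B gives the assertion about measures.

Let $h=h_{\rm top}(K)$. An ergodic measure of maximal entropy on $\Sigma$ shows that $\dim_HK\ge\varphi(h)$. For the upper bound, apply Lemma 2 with $U_i=\mathbb R^d$ if $c_i(\mathbb R^d)<h$, and $U_i=0$ otherwise. Since $\Sigma$ has $e^{nh+o(n)}$ words of length $n$, this covers $K$ by $e^{t\varphi(h)+o(t)}$ cubes of side $e^{-t}$.

**Part (2).** The first case was just proved, so let $d\le2$. We may replace $M$ by a nondegenerate power $M^p$. Indeed, averaging an $M^p$-ergodic measure over its images gives an $M$-ergodic measure of the same dimension.

If the characteristic polynomial is now irreducible, the argument for part (1) applies. Otherwise the eigenvalues are integers, and $W_i=\bigoplus_{j>i}E_j$ is rational. By (1),
$$h_P(W_i)\le h_P(U+W_i)+c_i(U)\le h_P(U)+c_i(U)\qquad(U\in\mathcal L).$$
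Since $c_i(W_i)=0$, we get $\Phi(P)=\sum_iw_ih_P(W_i)$. This function is affine and upper semicontinuous, so it has an ergodic maximizer on $\Sigma$. Proposition 3 and Theorem B finish the proof.

**Part (3).** It suffices to treat $d=3$, since for larger $d$ we can use $M\oplus2I$ and $K\times\{0\}$. Let
$$M=\begin{pmatrix}2&1&0\\1&3&0\\0&0&2\end{pmatrix},\qquad\lambda=\frac{5-\sqrt5}2,\qquad\lambda'=\frac{5+\sqrt5}2.$$
The upper block has eigenvalues $\lambda$ and $\lambda'$, and $\lambda^2<2$. The vectors $0,e_1,e_3$ are distinct modulo $M\mathbb Z^3$, so we may choose $D$ to contain them. We will alternate ever longer runs of digits from $\{0,e_1\}$ and from $\{0,e_3\}$.

*The choice of runs.* Let $A_\ell$ be the set of positive integers congruent to one of $1,\dots,\ell$ modulo $2\ell$. The set
$$\Big\{\sum_{j\in A_\ell}\epsilon_j\lambda^{-j}:\epsilon_j\in\{0,1\}\Big\}$$
is self-similar, with $2^\ell$ maps of ratio $\lambda^{-2\ell}$. There are no exact overlaps, because the minimal polynomial $x^2-5x+5$ divides no nonzero polynomial with coefficients $0,\pm1$.

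Hochman's theorem [11, Theorem 1.5] states that a self-similar set on the line with algebraic parameters and no exact overlaps has dimension equal to the minimum of $1$ and its similarity dimension. So this set has dimension $1$.

Consequently, for some multiple $n_\ell$ of $2\ell$, there is a set $\mathcal W_\ell$ of at least $\lambda^{n_\ell(1-1/\ell)}$ binary words of length $n_\ell$, supported on $A_\ell$, whose sums $\sum\epsilon_j\lambda^{-j}$ are $4\lambda^{-n_\ell}$-separated.

Partition $\mathbb N$ into consecutive blocks, using $\ell n_{\ell+1}$ blocks of length $n_\ell$ for $\ell=1,2,\dots$ in turn. The ratio of a block's length to the total length before it tends to $0$. In each block of length $n_\ell$ place a copy of $A_\ell\cap[1,n_\ell]$, and let $A$ be the union of these copies. Then $A$ has density $1/2$. The lengths of the runs of $A$ and of its complement tend to infinity.

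*The set $K$.* Let $\Sigma_0$ consist of the sequences with $\xi_j\in\{0,e_1\}$ for $j\in A$ and $\xi_j\in\{0,e_3\}$ for $j\notin A$. Let $\Sigma$ be the closure of
$$\{\sigma^k(0^r\xi):\xi\in\Sigma_0,\ k,r\ge0\}.$$
Then $\sigma\Sigma=\Sigma$. So $K=\pi(\Sigma)\bmod\mathbb Z^3$ is compact and $MK=K$.

*Its dimension.* Consider the linear map whose first coordinate is the $\lambda$-eigenfunctional equal to $1$ at $e_1$, and whose second coordinate is $x_3$. It sends $\pi(\Sigma_0)$ onto $F_1\times F_2$, where
$$F_1=\Big\{\sum_{j\in A}\epsilon_j\lambda^{-j}\Big\},\qquad F_2=\Big\{\sum_{j\notin A}\epsilon_j2^{-j}\Big\},\qquad\epsilon_j\in\{0,1\}.$$
Since $A$ has density $1/2$, we have $\dim_HF_2=1/2$.

Define a measure on $F_1$ by choosing a word of $\mathcal W_\ell$ uniformly and independently in each block. At the end $n$ of a block, the remaining tail is less than $3\lambda^{-n}$. So different choices up to that point give sets separated by gaps of at least $\lambda^{-n}$. Each of these sets has mass at most $\lambda^{-n+o(n)}$. Ratios of consecutive block ends tend to $1$, so the mass distribution principle gives $\dim_HF_1=1$. Therefore
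$$\dim_HK\ge\dim_HF_1+\dim_HF_2=\tfrac32.$$

*Its invariant measures.* An interval of length $n$ contains $o(n)$ endpoints of runs of $A$, uniformly in its position. So a word containing both $e_1$ and $e_3$ has frequency zero in every point of $\Sigma$. Every invariant measure on $\Sigma$ is therefore carried by $\{0,e_1\}^{\mathbb N}\cup\{0,e_3\}^{\mathbb N}$.

The image of the second set is a segment. The image of the first is covered by $2^n$ parallelograms with sides $O(\lambda^{-n})$ and $O(\lambda'^{-n})$. Its dimension is thus at most
$$1+\frac{\log(2/\lambda)}{\log\lambda'}<1.3.$$
Every invariant measure on $K$ lifts to an invariant measure on $\Sigma$, so this proves part (3). ∎

**Remark.** Nondegeneracy cannot be dropped from Theorem B. Let $M_0$ be the upper $2\times2$ block above, and let $M(x,y)=(M_0y,x)$ on $\mathbb T^4$. Its characteristic polynomial $x^4-5x^2+5$ is irreducible. The average of the Haar measures on $\mathbb T^2\times0$ and $0\times\mathbb T^2$ is ergodic, with entropy $\frac12\log5$ and dimension $2$. However, $\varphi(\frac12\log5)>2$.
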